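\documentclass{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{xspace}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\DPS}{\textsc{DynPS}\xspace}
\newcommand{\DDFT}{\textsc{DynDFT}\xspace}
\newcommand{\DKron}{\textsc{DynKron}\xspace}
\newcommand{\DEval}{\textsc{DynEval}\xspace}

\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Dynamic Fourier transforms and power sums below the square root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the dynamic discrete Fourier transform problem, an update changes one of $n$ inputs and a query asks for one of the $n$ outputs. Reif and Tate solved it in $O(\sqrt n)$ time per operation in 1997, and it has remained open whether the exponent $1/2$ is optimal, as it is for dynamic convolution in algebraic models. We show that it is not. We give a deterministic data structure with $O(n^{0.49998})$ worst-case update and query time for every length $n$ and over every field. The same bound holds for weighted power sums in which both weights and nodes may change. We also obtain $O(n^{0.499})$ time when $n$ is a power of two, and the same exponent for Kronecker products of small matrices and for dynamic polynomial evaluation over any finite field.
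\end{abstract}

\section{Introduction}
Many dynamic problems can be solved in roughly $\sqrt n$ time per operation by a simple compromise. One recomputes all answers every $\sqrt n$ updates, and corrects each answer for the updates made in between. For some algebraic problems nothing substantially better is possible. Frandsen, Hansen and Miltersen~\cite{FHM} proved $\Omega(\sqrt n)$ lower bounds for dynamic convolution and for the elementary symmetric functions, in models that include the real RAM. For the discrete Fourier transform (DFT) they obtained only $\Omega(\log^2 n/\log\log n)$, in a weaker model, against the $O(\sqrt n)$ upper bound of Reif and Tate~\cite{RT}. The DFT and convolution reduce to each other in the static setting, so one might expect $\sqrt n$ to be the right answer for both.

In this paper we show that the dynamic DFT is polynomially easier than dynamic convolution. We write $[n]=\{0,\dots,n-1\}$ and work with problems of the following form.

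\begin{problem}\label{prob}
Let $A(k,\gamma)$ be a fixed function of an index $k\in[n]$ and a label $\gamma$. A \emph{term} is a pair $(x,\gamma)$, and its value at $k$ is $x\cdot A(k,\gamma)$. Maintain a list of $n$ terms under updates that replace one term by another, and queries that ask for the sum of the values of all terms at a given $k$.
\end{problem}

For weighted power sums (\DPS) the labels are field elements $\beta$, called nodes, and $A(k,\beta)=\beta^k$, with $0^0=1$. The dynamic DFT (\DDFT) is the special case in which the $j$th node is always $\omega^j$, where $\omega^n=1$. For Kronecker products (\DKron) the labels are column indices and $A$ is an $n\times n$ Kronecker product of given square matrices. We also consider dynamic polynomial evaluation (\DEval). Here an update changes one coefficient of a polynomial $f$ of degree less than $n$ over $\F_q$, and a query asks for $f(z)$ at an arbitrary $z\in\F_q$.

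Our main result, Theorem~\ref{thm:ps}, solves \DPS over any field in $O(n^{0.49998})$ worst-case time per operation. This covers the DFT of every length, including prime lengths. Together with the lower bounds of~\cite{FHM}, it separates the DFT from convolution, and power sums from elementary symmetric functions. Theorem~\ref{thm:smooth} improves the exponent to $0.499$ when $n$ has only small prime factors, and gives the same exponent for \DKron. From it we derive a bound for \DEval in Theorem~\ref{thm:eval}. Table~\ref{t:summary} lists the results.

To beat the square root it suffices to preprocess about $\sqrt n$ terms in time polynomially less than $n$, so that their sum at any $k$ can be found in time polynomially less than $\sqrt n$. Splitting $k$ into two digits turns this sum into an entry of a matrix product. Alman and Vassilevska Williams~\cite{AV} recently showed how to preprocess a \emph{thin} matrix product in less time than it takes to write it down. However, our product is square, and its two factors already have $n$ entries each.

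We get around this in two ways. For general $n$ we split $k$ into three parts, which makes the factors small. We then use a three-factor identity to compress the contribution of each small group of terms. The compressed tables of all the groups can be added together without computing any of them separately, because they are themselves power sums. For smooth $n$ we instead group the terms by residue class, which turns the batch into many thin products.

We do not determine the optimal exponent, and the constants hidden in our bounds are far too large for practical use. Finding the true exponent of the dynamic DFT remains open.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|c|c|}
\hline
Problem & Setting & Previous bound & This paper\\
\hline
\DPS & any field & $\tO(n^{1/2})$ & $O(n^{0.49998})$\\
\DDFT & any length, any field & $\tO(n^{1/2})$ & $O(n^{0.49998})$\\
\DDFT & $n$ a power of two & $O(n^{1/2})$ & $O(n^{0.499})$\\
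\DKron & factors of order $n^{o(1)}$ & $n^{1/2+o(1)}$ & $O(n^{0.499})$\\
\DEval & any $\F_q$ & $n^{1/2+\eps}(\log q)^{O(1)}$ & $n^{0.499}(\log q)^{O(1)}$\\
\hline
\end{tabular}
\caption{Time per update or query. The previous bounds are the best known to us in the stated generality, and $\eps>0$ is an arbitrary constant. All new bounds are deterministic and worst-case.}\label{t:summary}
\end{table}

\section{Related work}
Reif and Tate~\cite{RT} introduced the framework of dynamic algebraic problems. Besides their bound for the DFT, they gave an $O(\sqrt{n\log n})$ bound for convolution by periodic recomputation. Clifford, Gr\o nlund, Larsen and Starikovskaya~\cite{CGLS} give a worst-case form of this lazy rebuilding for inner products and other functions of a pattern aligned with a text. Our Lemma~\ref{lem:lazy} adds an intermediate level to that scheme. The previous bound for \DEval in Table~\ref{t:summary} comes from applying lazy rebuilding to the static data structure of Kedlaya and Umans~\cite{KU}.

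A depth-two linear circuit with small degrees at its inputs and outputs is also a dynamic data structure. Such circuits beat the square root for Kronecker powers of a fixed matrix~\cite{Alman,AGP,AL}, with a general saving that tends to zero as the order of the matrix grows. For the Walsh--Hadamard transform Ye~\cite{Ye} achieves degree $O(n^{0.3779})$, so Theorem~\ref{thm:smooth} does not improve that case. We know of no such circuit for the DFT of a cyclic group. It is also shown in~\cite{Ye} that depth-two circuits for the complex DFT need $n^{1+\Omega(1)}$ wires. Our data structures are not of this kind, since what they store depends on the order of the updates.

The thin product data structure of Alman and Vassilevska Williams~\cite{AV} builds on Coppersmith's algorithm~\cite{Cop} and an identity of Sch\"onhage~\cite{Sch}. The method of Lemma~\ref{lem:digest} is theirs. We give a full proof because we need it for three factors, over arbitrary rings, and in a form that commutes with sums. Higher-order analogues of Sch\"onhage's construction and of rectangular matrix multiplication are studied in~\cite{CGMZ,Kwise}. The particular three-factor identity that we use is verified directly in Lemma~\ref{lem:schemes}. Lemma~\ref{lem:threeway} is a transposed form of an idea of N\"usken and Ziegler~\cite{NZ}.

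\section{Lazy rebuilding and compressed products}\label{sec:tools}
We use the algebraic RAM. A cell holds an $O(\log n)$-bit integer or an element of the ground ring, and an arithmetic operation or equality test takes unit time. The notation $\tO$ hides factors polynomial in $\log n$. We assume throughout that $n$ exceeds a suitable constant. We first reduce Problem~\ref{prob} to a static problem on a batch of terms.

\begin{lemma}\label{lem:lazy}
Let $t$ and $p$ be positive integers with $t$ even and $tp=O(n)$. Suppose that $A(k,\gamma)$ can be evaluated in $\tO(1)$ time, and that
\begin{enumerate}[(a)]
\item given $n$ terms, the answers to all $n$ queries can be computed in time $T_{\rm all}$;
\item any $t$ terms can be preprocessed in time $T_{\rm batch}$ into a structure of size $M$ that returns the sum of their values at any $k\in[n]$ in $\tO(t/p)$ time.
\end{enumerate}
Then Problem~\ref{prob} can be solved with worst-case update time $O(1+T_{\rm batch}/t+T_{\rm all}/(tp))$ and worst-case query time $\tO(t)$. The space is $O(n+T_{\rm all}+T_{\rm batch}+pM)$ and the initialisation time is $O(n+T_{\rm all})$.
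\end{lemma}
\begin{proof}
An update that replaces $(x,\gamma)$ by $(x',\gamma')$ appends the terms $(-x,\gamma)$ and $(x',\gamma')$ to a log. We cut the log into \emph{blocks} of $t$ terms and \emph{phases} of $p$ blocks. At initialisation we compute a table of all answers.

We run two background jobs, dividing their work evenly among the updates. During the $t/2$ updates of a block we preprocess the preceding block using (b). During the $tp/2$ updates of a phase we replay the preceding phase on a second copy of the list of terms, and compute all answers for that copy using (a). This gives the update time.

At any moment we hold a finished table for the state at the start of the preceding phase, or for the initial state if we are in the first phase. The answer to a query is its entry in this table plus the values of the terms logged since then. These lie in at most $2p$ blocks. We evaluate the last two blocks term by term in $\tO(t)$ time. Each of the others has been preprocessed and takes $\tO(t/p)$ time. Older blocks and tables are discarded.
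\end{proof}

We next describe the identities from which the batch structures are built. A \emph{scheme of order $\rho$} has finite sets $O_1,\dots,O_\rho$ of \emph{outer} symbols and a finite set $E$ of \emph{inner} symbols, disjoint from them. Put $\Omega=O_1\times\dots\times O_\rho$ and $N=|\Omega|$, and let $\Omega^\circ$ be $\Omega$ with one extra symbol $\circ$. We require $|O_\nu|+|E|\le N+1$ for each $\nu$. For each $\alpha\in\Omega^\circ$ the scheme specifies a sign $\sigma(\alpha)=\pm1$ and linear forms with integer coefficients
\[
\lambda_{\nu,\alpha}=\sum_{e\in O_\nu\cup E}c_\nu(\alpha,e)\,\xi_{\nu,e}\qquad(\nu=1,\dots,\rho)
\]
in variables $\xi_{\nu,e}$. They must satisfy two conditions.
\begin{enumerate}[(S1)]
\item If $\alpha=(o_1,\dots,o_\rho)\in\Omega$ and $o\in O_\nu$, then $c_\nu(\alpha,o)$ is $1$ when $o=o_\nu$ and $0$ otherwise.
\item $\sum_{\alpha\in\Omega^\circ}\sigma(\alpha)\prod_\nu\lambda_{\nu,\alpha}=\sum_{e\in E}\prod_\nu\xi_{\nu,e}$.
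\end{enumerate}

Fix a scheme of constant size and integers $0<h<m<L=O(\log n)$. Define
\[
K=\binom Lm,\qquad D=|E|^m,\qquad s_\nu=|O_\nu|^{L-m},\qquad S=\prod_\nu s_\nu=N^{L-m},\qquad \Lambda=(N+1)^L,
\]
\[
C=\sum_{i\le m-h}\binom Li N^{L-i},\qquad Q=\sum_{i\le h}\binom mi N^i .
\]
An \emph{operand} on side $\nu$ is an array $X_\nu[I,r,d]$ over a commutative ring, where $I\in[K]$, $r\in[s_\nu]$ and $d\in[D]$. Given one operand on each side, we are interested in the $KS$ values
\[
Z[I,r_1,\dots,r_\rho]=\sum_{d\in[D]}\prod_\nu X_\nu[I,r_\nu,d].
\]

We identify $I$ with a set of $m$ of the positions $1,\dots,L$, we identify $r$ with a string in $O_\nu^{L-m}$, and we identify $d$ with a string in $E^m$. Writing $d$ in the positions $I$ and $r$ in the other positions identifies the triples $(I,r,d)$ with the strings $u\in(O_\nu\cup E)^L$ that have exactly $m$ inner symbols. We put $X_\nu[u]=0$ for all other strings. The \emph{code} of $X_\nu$ is the array
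\[
\widehat X_\nu(\tau)=\sum_u X_\nu[u]\prod_{\ell=1}^L c_\nu(\tau_\ell,u_\ell),\qquad \tau\in(\Omega^\circ)^L ,
\]
and we write $\Pi(\tau)=\prod_\nu\widehat X_\nu(\tau)$. A string $\tau$ is \emph{light} if it contains $\circ$ at most $m-h$ times. There are $C$ light strings.

\begin{lemma}\label{lem:digest}
The code of an operand is linear in the operand and can be computed in $\tO(\Lambda)$ time. Moreover, there is a fixed linear map, computable in $\tO(C)$ time, that takes the values $\Pi(\tau)$ for light $\tau$ to a list called the \emph{digest}, with the following property. Each $Z[I,r_1,\dots,r_\rho]$ is a signed sum of at most $Q$ quantities, each of which is an entry of the digest or a value $\Pi(\tau)$. The choice of quantities and signs does not depend on the operands and can be generated in $\tO(Q)$ time.
\end{lemma}
\begin{proof}
To compute a code, apply the matrix $c_\nu$ at one position at a time. There are $L$ steps, and every intermediate array has at most $\Lambda$ entries.

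A \emph{pattern} is a string of length $L$ over $\Omega^\circ\cup\{*\}$. For $\alpha\in\Omega^\circ$ let $\phi(\alpha;e_1,\dots,e_\rho)=\prod_\nu c_\nu(\alpha,e_\nu)$, and let $\phi(*;\cdot)=\sum_{\alpha\in\Omega^\circ}\sigma(\alpha)\phi(\alpha;\cdot)$. For a pattern $\pi$ define
\[
\val(\pi)=\sum_{u_1,\dots,u_\rho}\ \prod_\nu X_\nu[u_\nu]\ \prod_{\ell=1}^L\phi(\pi_\ell;u_{1,\ell},\dots,u_{\rho,\ell}).
\]
If $\pi$ has no star then $\val(\pi)=\Pi(\pi)$. Otherwise, writing $\pi^\alpha$ for $\pi$ with its first star replaced by $\alpha$, we have
\begin{equation}\label{eq:expand}
\val(\pi)=\sum_{\alpha\in\Omega^\circ}\sigma(\alpha)\val(\pi^\alpha).
\end{equation}

Given $(I,r_1,\dots,r_\rho)$, let $\pi_0$ have stars in the positions $I$, and in the other positions the symbols of $\Omega$ whose $\nu$th components spell $r_\nu$. We claim that $\val(\pi_0)=Z[I,r_1,\dots,r_\rho]$. By (S2), $\phi(*;e_1,\dots,e_\rho)$ is $1$ if all the $e_\nu$ are the same inner symbol and $0$ otherwise. Hence in a non-zero summand all the $u_\nu$ carry the same inner string $d$ on $I$. Each $u_\nu$ has exactly $m$ inner symbols, so its remaining symbols are outer. By (S1) they spell $r_\nu$, and the coefficient of the summand is $1$. This proves the claim.

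Call a pattern \emph{stored} if it has at most $m-h$ symbols from $\{\circ,*\}$ and every $\circ$ precedes every star. The digest consists of the values of the stored patterns. A stored pattern is determined by its number of stars and by the light string obtained on changing its stars to $\circ$. There are therefore at most $(L+1)C$ of them. If $\pi$ is stored and has a star, then every $\pi^\alpha$ is stored and has one star fewer. So~\eqref{eq:expand} computes the digest from the light values $\Pi(\tau)$ with $O(LC)$ additions and subtractions. Indexing the patterns in a trie adds only a factor polynomial in $L$.

Finally, expand $\val(\pi_0)$ repeatedly by~\eqref{eq:expand}. Stop a branch as soon as $h$ symbols of $\Omega$ have been substituted along it or no star remains. In the first case the branch ends at a stored pattern, and in the second it ends at a value $\Pi(\tau)$. A branch is determined by which positions of $I$ received symbols of $\Omega$, of which there are at most $h$, and by those symbols. There are thus at most $Q$ branches.
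\end{proof}

The next lemma provides two schemes for which the digest is smaller than $Z$, and a query is cheaper than a sum of $D$ products, both by a factor of about $p$.

\begin{lemma}\label{lem:schemes}
There are schemes with the following parameters for every $h\ge1$.
\begin{enumerate}[(a)]
\item Order $3$, with $m=10h$, $L=330h$ and $p=2^h$:
\[
D=p^{10},\qquad p^{1280}\le KS\le\Lambda\le p^{1350},\qquad C\le 2KS/p,\qquad Q\le D/p .
\]
\item Order $2$, with $m=4h$, $L=100h$ and $p=3^h$:
\[
D=256^h,\qquad s_1=s_2=p^{96},\qquad K\le p^{100},\qquad \Lambda=\tO(p^3KS),\qquad C=\tO(KS/p),\qquad Q\le D/p .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In both parts we use the bound $Q\le y^{-h}(1+Ny)^m$, which holds for $0<y\le1$.

(a) Take outer variables $x_i$, $y_j$, $z_{k,d}$ and inner variables $x'_d$, $y'_d$, $z'_d$ on the three sides, where $i,j,k,d\in\{0,1\}$. Thus $N=16$ and $|E|=2$. The identity is
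\begin{multline*}
\sum_{i,j,k,d}(-1)^{i+j+k+1}\,(x_i+j\,x'_d)(y_j+k\,y'_d)(z_{k,d}+i\,z'_d)\\
-(x_1-x_0)(y_1-y_0)\sum_d(z_{1,d}-z_{0,d})\;=\;\sum_d x'_dy'_dz'_d ,
\end{multline*}
where the subtracted product is the one indexed by $\circ$. To verify it, fix $d$ and expand the product inside the first sum into eight monomials. The signed sum over $i,j,k$ cancels any monomial that is independent of one of $i,j,k$. A monomial that takes $j\,x'_d$ from the first bracket depends on $i$ only if it takes $i\,z'_d$ from the third. It then depends on $k$ only if it takes $k\,y'_d$ from the second. By the cyclic symmetry of this argument, only $x_iy_jz_{k,d}$ and $ijk\,x'_dy'_dz'_d$ survive. They contribute $(x_1-x_0)(y_1-y_0)(z_{1,d}-z_{0,d})$ and $x'_dy'_dz'_d$. This proves (S2), and (S1) is immediate.

We have $D=2^{10h}$, $S=16^{320h}=p^{1280}$ and $\Lambda=17^{330h}\le p^{1350}$. Let $b_i=\binom Li16^{L-i}$, so that $KS=b_m\le\Lambda$. For $1\le i\le m$,
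\[
\frac{b_{i-1}}{b_i}=\frac{16i}{L-i+1}\le\frac{160h}{320h}=\frac12 .
\]
Hence $C\le2b_{m-h}\le2KS/p$. Taking $y=1/144$ gives $Q\le(144\,(10/9)^{10})^h\le512^h=D/p$.

(b) This is Sch\"onhage's identity~\cite{Sch}. Take outer variables $x_i,y_j$ for $i,j\in\{1,2,3\}$ and inner variables $x'_{ij},y'_{ij}$ for $i,j\in\{1,2\}$, so that $N=9$ and $|E|=4$. Extend the inner variables to $3\times3$ arrays of linear forms as follows. The third column of $x'$ is zero and each of its columns sums to zero. The third row of $y'$ is zero and each of its rows sums to zero. Then $\sum_{i,j}x_iy'_{ij}=\sum_{i,j}x'_{ij}y_j=0$, and so
\[
\sum_{i,j\le3}(x_i+x'_{ij})(y_j+y'_{ij})-\Big(\sum_ix_i\Big)\Big(\sum_jy_j\Big)=\sum_{i,j\le2}x'_{ij}y'_{ij}.
\]

The values of $D$, $s_1$, $s_2$ are immediate, and $K\le2^L\le p^{100}$. Taking $y=1/27$ gives $Q\le(27\,(4/3)^4)^h=D/p$. The standard bound $\binom Lm\ge\frac1{L+1}\cdot\frac{L^L}{m^m(L-m)^{L-m}}$ gives
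\[
(L+1)K\ge\big(25^4(25/24)^{96}\big)^h\ge(1.95\cdot10^7)^h .
\]
On the other hand,
\begin{align*}
C&\le(32/9)^{3h}(9+9/32)^{L}=S\,\big(9\cdot32^3(33/32)^{100}\big)^h\le S\,(6.5\cdot10^6)^h,\\
\Lambda&=S\,\big(10^4(10/9)^{96}\big)^h\le S\,(2.5\cdot10^8)^h .
\end{align*}
It follows that $C\le(L+1)KS/p$ and $\Lambda\le(L+1)p^3KS$.
\end{proof}

\section{Upper bounds for \DPS and \DDFT}\label{sec:general}
In this section we work over an arbitrary field $\F$ and use the following known results. Polynomials of degree $O(a)$ can be multiplied, and interpolated at distinct nodes, in $\tO(a)$ operations~\cite{CK,GG}. Given $O(a)$ terms $(x_j,\beta_j)$, the first $O(a)$ power sums $\sum_jx_j\beta_j^k$ can also be computed in $\tO(a)$ operations: add the fractions $x_j/(1-\beta_jY)$ in a binary tree and expand the result as a power series. Finally, for every $\eps>0$ there is a bilinear algorithm over $\F$ that multiplies a $b\times b^{0.3}$ matrix by a $b^{0.3}\times b$ matrix in $O(b^{2+\eps})$ operations~\cite{LG}.

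We first show how to evaluate a three-way sum in time close to the size of its output when one of the three factors is geometric.

\begin{lemma}\label{lem:threeway}
Let $a\le t$ and $\lceil t/a\rceil\le b^{0.3}$. Suppose that we are given at most $t$ distinct nodes $\beta_j\in\F$, and elements $V_{j,u},W_{j,v}\in\F$ for $u,v\in[b]$. For any fixed $\eps>0$, all the sums
\[
T[w,u,v]=\sum_j\beta_j^{\,w}\,V_{j,u}W_{j,v}\qquad(w\in[a],\ u,v\in[b])
\]
can be computed in $\tO(ab^{2+\eps})$ time.
\end{lemma}
\begin{proof}
Partition the indices $j$ into $e=\lceil t/a\rceil$ sets $J_1,\dots,J_e$ of size at most $a$. For each $i$ and $u$, interpolate coefficients $f_{i,u,l}$, $l\in[a]$, such that $\sum_lf_{i,u,l}\beta_j^l=V_{j,u}$ for all $j\in J_i$. For each $i$ and $v$, compute the power sums $g_{i,v,l}=\sum_{j\in J_i}W_{j,v}\beta_j^l$ for $l\in[2a]$. This takes $\tO(eab)$ time. Now
\[
T[w,u,v]=\sum_{i=1}^e\sum_{l\in[a]}f_{i,u,l}\;g_{i,v,w+l},
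\]
which is the coefficient of $Y^{w+a-1}$ in
\[
\sum_{i=1}^e\Big(\sum_{l\in[a]}f_{i,u,l}Y^{a-1-l}\Big)\Big(\sum_{l\in[2a]}g_{i,v,l}Y^l\Big).
\]
As $u$ and $v$ vary, these polynomials form the product of a $b\times e$ matrix and an $e\times b$ matrix over $\F[Y]$. We run the bilinear algorithm on these matrices. Each of its $O(b^{2+\eps})$ operations acts on polynomials of degree $O(a)$ and takes $\tO(a)$ time.
\end{proof}

We can now construct the batch structure required by Lemma~\ref{lem:lazy}.

\begin{lemma}\label{lem:batch}
Let $h$ be the least integer for which $p=2^h$ satisfies $p^{18001}\ge n$, and let $t=p^{9000}$. Any $t$ terms $(x,\beta)$ can be preprocessed in $\tO(p^{18000.005})$ time into a structure of size $\tO(p^{18000})$ that returns $\sum x\beta^k$ for any $k\in[n]$ in $\tO(t/p)$ time.
\end{lemma}
\begin{proof}
We use the scheme of Lemma~\ref{lem:schemes}(a), and set
\[
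a=p^{7660},\qquad b=\Big\lceil\sqrt{p^{18001}/(aKS)}\,\Big\rceil .
\]
Then $n\le aKSb^2=O(p^{18001})$. Since $p^{1280}\le KS\le p^{1350}$, we have $p^{4495}\le b\le a$. In particular $t/a=p^{1340}\le b^{0.3}$.

\emph{Operands.} Merge terms with equal nodes by adding their weights, using $O(t^2)=O(p^{18000})$ equality tests. Pad the list back to length $t$ with dummy terms of weight zero. Divide it into $t/D=p^{8990}$ groups of $D$ terms, and let $(x_{g,d},\beta_{g,d})$ be term $d$ of group $g$. By mixed-radix expansion, every $k\in[n]$ can be written uniquely as $k=k_1+k_2+k_3$ with
\[
k_1=w+a(I+Kr_1),\qquad k_2=aK(s_1r_2+Su),\qquad k_3=aK(s_1s_2r_3+Sbv),
\]
where $w\in[a]$, $I\in[K]$, $r_\nu\in[s_\nu]$ and $u,v\in[b]$. For each group $g$ and all $w,u,v$, define operands
\[
X_1^{g,w}[I,r_1,d]=x_{g,d}\,\beta_{g,d}^{\,k_1},\qquad
X_2^{g,u}[I,r_2,d]=\beta_{g,d}^{\,k_2},\qquad
X_3^{g,v}[I,r_3,d]=\beta_{g,d}^{\,k_3}.
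\]
Let $Z^{g,w,u,v}$ and $\Pi^{g,w,u,v}$ be the arrays of Section~\ref{sec:tools} for these three operands. The required answer at $k$ is
\begin{equation}\label{eq:answer}
\sum_g\sum_dx_{g,d}\,\beta_{g,d}^{\,k}=\sum_gZ^{g,w,u,v}[I,r_1,r_2,r_3].
\end{equation}

\emph{Codes.} We compute and store the codes of all the operands. Each operand has at most $\Lambda$ entries, and each entry is found by repeated squaring. The time and space are
\[
\tO\big((t/D)(a+2b)\Lambda\big)=\tO(p^{8990+7660+1350})=\tO(p^{18000}).
\]

\emph{Totals.} For every light $\tau$ and all $w,u,v$ we compute
\[
T_\tau[w,u,v]=\sum_g\Pi^{g,w,u,v}(\tau).
\]
Let $\kappa_{g,d}$ be the code of the operand obtained from $X_1^{g,0}$ by setting to zero all entries whose last index is not $d$. Computing all these codes takes $\tO(t\Lambda)=\tO(p^{10350})$ time. By linearity, $\widehat X_1^{g,w}(\tau)=\sum_d\beta_{g,d}^{\,w}\,\kappa_{g,d}(\tau)$. Therefore
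\[
T_\tau[w,u,v]=\sum_{g,d}\beta_{g,d}^{\,w}\cdot\big(\kappa_{g,d}(\tau)\,\widehat X_2^{g,u}(\tau)\big)\cdot\widehat X_3^{g,v}(\tau).
\]
Dummy terms have $\kappa_{g,d}=0$ and can be omitted, and the remaining nodes are distinct. For each $\tau$ this is thus an instance of Lemma~\ref{lem:threeway}, whose input takes $\tO(tb)=\tO(ab^2)$ time to write down. We apply that lemma with $\eps=10^{-6}$, so that $b^\eps=O(p^{0.005})$. As $C\le2KS/p$, the time over all light strings is
\[
\tO(Cab^{2+\eps})=\tO\big(b^\eps\cdot aKSb^2/p\big)=\tO(p^{18000.005}).
\]

\emph{Digests.} For each $(w,u,v)$ we apply the linear map of Lemma~\ref{lem:digest} to the values $T_\tau[w,u,v]$ and store the result. By linearity, this is the sum over $g$ of the digests of the individual groups. The time and space are $\tO(Cab^2)=\tO(p^{18000})$.

\emph{Queries.} By Lemma~\ref{lem:digest}, each summand on the right of~\eqref{eq:answer} is a signed sum of at most $Q$ digest entries and values $\Pi^{g,w,u,v}(\tau)$, with the same choice of entries, strings and signs for every $g$. For a digest entry, the sum over $g$ has been stored. For a string $\tau$, we compute the sum over $g$ directly from the stored codes, using $O(t/D)$ operations. The query time is $\tO(Qt/D)=\tO(t/p)$.
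\end{proof}

\begin{theorem}\label{thm:ps}
Over any field, \DPS can be solved deterministically in $O(n^{0.49998})$ worst-case time per update and query, with $\tO(n)$ space and initialisation time. The same bounds hold for \DDFT of every length $n$.
\end{theorem}
\begin{proof}
We apply Lemma~\ref{lem:lazy} with the values of $t$ and $p$ from Lemma~\ref{lem:batch}, noting that $p^{18001}=\Theta(n)$. All $n$ power sums can be computed in $T_{\rm all}=\tO(n)$ time. The query time is $\tO(p^{9000})$, and the update time is
\[
\tO\big(p^{18000.005}/t+n/(tp)\big)=\tO(p^{9000.005}).
\]
Both bounds are $O(n^{0.49998})$, since $9000.005/18001<0.499973$. The space is $\tO(n+p\cdot p^{18000})=\tO(n)$. Finally, \DDFT is a special case of \DPS.
\end{proof}

\section{Upper bounds for smooth \DDFT, \DKron and \DEval}\label{sec:smooth}
We now obtain a larger saving for matrices with a recursive structure, over any commutative ring. Call an $n\times n$ matrix $A$ \emph{$s$-smooth} if one of the following holds.
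\begin{itemize}
\item $A[k,j]=\omega^{jk}$, where $\omega^n=1$ and every prime factor of $n$ is at most $s$.
\item $A$ is a Kronecker product of given square matrices whose orders lie between $2$ and $s$.
\end{itemize}
An entry of such a matrix can be computed in $\tO(1)$ time. A product $Ax$ can be computed in $\tO(sn)$ time, by the Cooley--Tukey algorithm or by applying one Kronecker factor at a time. The next lemma divides the columns into buckets within which $A$ has a short description.

\begin{lemma}\label{lem:split}
Let $A$ be $s$-smooth and $1\le B_0\le n$. There are integers $B\le B_0$ and $a\le2s^{3/2}\sqrt{n/B_0}$, maps $\theta:[n]\to[B]$ and $r,c:[n]\to[a]$, and functions $U,V,W$, all computable in $\tO(1)$ time, such that
\[
A[k,j]=W(k,\theta(j))\cdot U(r(k),j)\cdot V(c(k),j).
\]
\end{lemma}
\begin{proof}
List the prime factors of $n$ with multiplicity, or the orders of the Kronecker factors. Let $B$ be the product of the longest prefix of this list whose product is at most $B_0$. Then $B>B_0/s$, so $M=n/B$ is less than $sn/B_0$.

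For the DFT, take $a=\lceil\sqrt M\,\rceil$ and $\theta=j\bmod B$, and write $k\bmod M=r+ac$ with $r,c\in[a]$. Since $B$ divides $j-\theta$ and $\omega^{BM}=1$,
\[
\omega^{jk}=\omega^{\theta k}\cdot\omega^{(j-\theta)r}\cdot\omega^{(j-\theta)ac}.
\]

For a Kronecker product, write $A=A'\otimes A''\otimes A'''$, where $A'$ has order $B$ and $A''$ is the longest prefix of the remaining factors of order at most $\sqrt M$. Both $A''$ and $A'''$ have order at most $s\sqrt M$. Let $\theta(j)$ be the column index in $A'$, and let $r(k)$ and $c(k)$ be the row indices in $A''$ and $A'''$. The functions $W,U,V$ are the corresponding entries of the three matrices.
\end{proof}

\begin{theorem}\label{thm:smooth}
Let $A$ be an $s$-smooth matrix over a commutative ring. A vector $x$ can be maintained deterministically under changes to single entries, with queries for single entries of $Ax$, in $\tO(s^3n^{0.4989})$ worst-case time per operation. The space and initialisation time are $\tO(s^3n)$. In particular, the time per operation is $O(n^{0.499})$ for \DDFT when $n$ is a power of two, and for \DKron with factors of order $n^{o(1)}$.
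\end{theorem}
\begin{proof}
Let $h$ be the least integer for which $p=3^h$ satisfies $p^{389}\ge n$. We use the scheme of Lemma~\ref{lem:schemes}(b), and set $B_0=p^{189}$ and $t=DB_0$. Since $3^5\le256\le3^{5.05}$, we have $p^{194}\le t\le p^{194.05}$. Apply Lemma~\ref{lem:split}, and put $f=\lceil2s^{3/2}p^4\rceil$. Then $a\le fp^{96}$. By extending $U$ and $V$ with zeros we may assume that $a=fp^{96}$.

Consider a batch of $t$ terms $(x,j)$. Sort them by the bucket $\theta(j)$ and cut each bucket into groups of $D$ terms, padding its last group with terms of weight zero. There are $G\le t/D+B\le2p^{189}$ groups. Suppose group $g$ lies in bucket $\theta_g$ and has terms $(x_{g,d},j_{g,d})$. Its contribution at $k$ is
\[
W(k,\theta_g)\sum_{d\in[D]}U_g[r(k),d]\,V_g[c(k),d],
\]
where $U_g[r,d]=x_{g,d}\,U(r,j_{g,d})$ and $V_g[c,d]=V(c,j_{g,d})$ are $a\times D$ matrices.

Collect the groups into $\lceil G/K\rceil$ bundles of $K$ groups, padding the last bundle with zero matrices. Index the groups within a bundle by $I\in[K]$. Cut every $U_g$ and $V_g$ into $f$ strips of $p^{96}$ rows. The $i$th strips of the matrices $U_g$ in a bundle together form an operand on side $1$, and the $i$th strips of the matrices $V_g$ form an operand on side $2$. For each bundle we store the codes of these $2f$ operands and the digests of all $f^2$ pairs. As $f\ge p^4$, the time and space for one bundle are
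\[
\tO(f\Lambda+f^2C)=\tO(fp^3KS+f^2KS/p)=\tO(f^2KS/p)=\tO(s^3Kp^{199}).
\]
Since $K\le p^{100}$, we have $\lceil G/K\rceil K\le3p^{189}$. The whole batch therefore takes $\tO(s^3p^{388})$ time and space. By Lemma~\ref{lem:digest}, the contribution of one group at any $k$ can be recovered in $\tO(Q)$ time. A query to the batch takes $\tO(GD/p)=\tO(t/p)$ time.

We now apply Lemma~\ref{lem:lazy} with $T_{\rm all}=\tO(sn)$. The query time is $\tO(p^{194.05})$, and the update time is
\[
\tO\big(s^3p^{388}/t+sn/(tp)\big)=\tO(s^3p^{194}).
\]
The space is $\tO(s^3p^{389})$. The claim follows from $p^{389}=\Theta(n)$ and $194.05/389<0.4989$.
\end{proof}

The exponent in Theorem~\ref{thm:smooth} does not deteriorate with the order of the Kronecker factors, beyond the factor $s^3$. This lets us combine it with the lifting technique of Kedlaya and Umans~\cite{KU}, which produces large factors. We assume that $\F_q$ is given as $\F_\chi[Y]/(g)$, with $\chi$ prime and $g$ irreducible of degree $e$.

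\begin{theorem}\label{thm:eval}
Over any finite field $\F_q$, \DEval can be solved deterministically on the word RAM in $n^{0.499}(\log q)^{O(1)}$ worst-case time per update and query. The space and initialisation time are $n^{1.0001}(\log q)^{O(1)}$.
\end{theorem}
\begin{proof}
Let $\mu=10^5$ and $d=\lceil n^{1/\mu}\rceil$, and let $j_0,\dots,j_{\mu-1}$ be the digits of $j$ in base $d$. If $f$ has coefficients $x_j$, then
\[
f(z)=\sum_jx_j\prod_{i\in[\mu]}z_i^{\,j_i},\qquad\text{where } z_i=z^{d^i}.
\]
For $x\in\F_q$, let $\bar x\in\mathbb Z[Y]$ be its representative of degree less than $e$ with coefficients in $[\chi]$. Define
\[
H=\sum_j\bar x_j\prod_{i\in[\mu]}\bar z_i^{\,j_i}\ \in\ \mathbb Z[Y].
\]
Reducing $H$ modulo $\chi$ and $g$ gives $f(z)$, so it suffices to find $H$. Each summand is a product of at most $\mu d$ representatives, and each representative satisfies $\bar x(1)\le e\chi\le q$. Hence $\deg H<\mu de$, and the coefficients of $H$ are non-negative and at most $H(1)\le nq^{\mu d}$. The product of the primes in $(B,2B]$ is $2^{\Omega(B)}$. We can therefore choose $B=O(d\log q)$ such that $B\ge\mu de$ and this product exceeds $nq^{\mu d}$.

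For each prime $\ell\in(B,2B]$ and each $y\in[\ell]$ we maintain a vector over $\F_\ell$ indexed by $[\ell]^\mu$. Its entry at $(j_0,\dots,j_{\mu-1})$ is $\bar x_j(y)\bmod\ell$ for $j\in[n]$, and its other entries are zero. We apply Theorem~\ref{thm:smooth} to this vector and the $\mu$th Kronecker power of the Vandermonde matrix $(c^i)_{c,i\in[\ell]}$ over $\F_\ell$. An update to $f$ changes one entry of each vector. The output entry at $(\bar z_0(y),\dots,\bar z_{\mu-1}(y))\bmod\ell$ is $H(y)\bmod\ell$. One query to each structure thus gives $H\bmod\ell$ by interpolation for every $\ell$, and then $H$ by the Chinese remainder theorem. This reconstruction takes $\tO(B^3)$ time.

There are $O(B^2)$ structures. Each has factors of order at most $2B$ and dimension at most $(2B)^\mu=n(\log q)^{O(1)}$. Since $B^5=n^{0.00005}(\log q)^{O(1)}$, an operation takes $\tO(n^{0.49895})(\log q)^{O(1)}$ time in total. The space and initialisation time are $\tO(n^{1.00005})(\log q)^{O(1)}$.
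\end{proof}

\end{document}
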